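\documentclass{scrartcl}
\usepackage{amsmath,amssymb,amsthm,stmaryrd}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{convention}[theorem]{Convention}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\g}{\mathfrak g}
\newcommand{\D}{\mathcal D}
\newcommand{\ar}[1]{\llbracket #1\rrbracket}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\area}{area}

\title{A non-abelian Wolfe theorem through gauge fixing at all scales}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Wolfe's theorem recovers a differential form from its integrals, provided that these are bounded by length on segments and by area on boundaries of triangles. For connections with a non-abelian structure group only the second bound is gauge invariant. We show that it suffices. An arbitrary multiplicative assignment of elements of a compact Lie group to the segments of a cube, with holonomy around triangles bounded by area, is gauge equivalent to the parallel transport of a log-Lipschitz connection with bounded curvature. The best constant in the bound is the norm of the curvature.

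Fractional bounds are treated by the same construction. They characterize H\"older continuous connections and, for exponents between $2/3$ and $1$, the gauge orbits of the rough connections used in stochastic Yang--Mills theory. The result is a rough Uhlenbeck theorem that holds in every dimension and assumes nothing beyond the size of the holonomy of triangles. As an application, the Yang--Mills field on any closed surface is represented by a connection of regularity $C^{-\kappa}$, for any small $\kappa>0$.
\end{abstract}

\tableofcontents

\section{Introduction}

Geometric integration theory describes a differential form by its integrals. A theorem of Wolfe \cite{Wo,Wh} says that nothing is lost in this description. An additive function on segments, bounded by length and with coboundary bounded by area, is integration of a bounded $1$-form with bounded exterior derivative.

In gauge theory the integral over a segment is replaced by parallel transport. The transport along an open segment can be changed at will by a gauge transformation, so only the holonomy of loops carries information. This leads to the following problem.

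\begin{quote}
\emph{Which bounds on the holonomy of triangles guarantee that a multiplicative function on segments is, in some gauge, the parallel transport of a connection of prescribed regularity?}
\end{quote}

The reconstruction theorems of differential geometry assume that holonomy depends smoothly on the loop. Uhlenbeck's theorem assumes that a Sobolev connection is already given. Neither applies to the random holonomies of two-dimensional Yang--Mills theory, for which a triangle of area $s$ has holonomy of size about $\sqrt s$.

We solve the problem on a cube of any dimension, for compact structure groups and for all exponents $\alpha\in(\frac23,1)\cup(1,2]$. Here $\alpha$ is the order of the holonomy of a small triangle in terms of its diameter, and the connection has regularity $\alpha-1$. The gauge comes from a single recursion which averages local frames at successive dyadic scales. No elliptic equation is solved.

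\medskip
\noindent\textbf{Contributions}
\begin{enumerate}
\item In Section~\ref{sec:gauge} we construct the gauge. For every $\alpha\in(0,1)$, an area bound of order $\alpha/2$ on triangles gives a gauge in which the transport along segments is $\alpha$-H\"older. The obvious radial gauge gives only the exponent $\alpha/2$.
\item In Section~\ref{sec:cont} we prove the non-abelian Wolfe theorem, with the sharp constant for the curvature, and its version for H\"older continuous connections.
\item In Section~\ref{sec:young} we give a gauge invariant description of the space $\Omega_\alpha$ of rough connections of \cite{CCHS} modulo gauge. It comes with a polynomial bound on a representative of each orbit.
\item In Section~\ref{sec:YM} we apply this to the Yang--Mills field on an arbitrary closed surface, with an arbitrary compact connected structure group.
\end{enumerate}
We give no characterization at $\alpha=1$. For $\alpha\le\frac23$ we obtain the gauge, but we do not characterize the resulting class of connections.

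\medskip
\noindent\textbf{Related works}

Wolfe's theorem was extended to Sobolev cochains in \cite{PRW}, and a fractional abelian theory is developed in \cite{CSi}. The reconstruction of a connection from smooth holonomy data is due to Barrett \cite{Ba}; see also \cite{CP,SW}. Gauge fixing under integral bounds on the curvature goes back to Uhlenbeck \cite{Uh}.

The closest work is that of Chevyrev \cite{Ch} and Chevyrev--Shen \cite{CSh}. They fix the gauge of a lattice field on the two-dimensional torus by a dyadic approximation of the Landau gauge, and deduce that the Yang--Mills measure there is carried by connections of regularity $C^{-\kappa}$. The idea of choosing the gauge scale by scale, and a two-dimensional lattice form of Theorem~\ref{thm:main}(iv), come from these papers. Their estimates on line integrals use, besides the holonomy of rectangles, a variation norm of the development of each rectangle into lassos. Our hypothesis involves only the first kind of quantity, is also necessary, and is not tied to dimension two. On general surfaces, the Yang--Mills measure has recently been constructed as a random distribution in a Morse gauge \cite{DN,CDGRT}. Other gauges, non-orientable surfaces, and the relation to L\'evy's holonomy process appear among the open questions in \cite[Section~2.4.1]{CDGRT}. We start from L\'evy's process, and we do not compare our connection with the one in Morse gauge.

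Two further ingredients are classical. Averaging almost compatible frames by a centre of mass is the method of Grove, Karcher and Ruh \cite{GKR}. Improving an approximation by patching at each scale is modelled on Reifenberg's disc theorem \cite{Re}.

\section{Preliminaries: transports and triangles}
\label{sec:prelim}

\begin{convention}
Throughout, $Q=[0,1]^d$ with $d\ge2$, and $G\subset U(N)$ is a closed subgroup with Lie algebra $\g$. We write $|\cdot|$ for the Euclidean norm of a vector and for the operator norm of a matrix. Constants $C$ depend only on $d$, $G$ and the exponents, unless stated otherwise.
\end{convention}

\begin{definition}
A \textbf{transport} is a map $U\colon Q\times Q\to G$ such that
\[
U(x,y)U(y,z)=U(x,z)\qquad\text{whenever $x,y,z$ are collinear.}
\]
For an arbitrary function $g\colon Q\to G$, the transport $U^g(x,y)=g(x)U(x,y)g(y)^{-1}$ is called \textbf{gauge equivalent} to $U$. We put
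\[
h_U(x,y,z)=|U(x,y)U(y,z)U(z,x)-1|=|U(x,y)U(y,z)-U(x,z)|
\]
and, with suprema over non-degenerate triangles $\Delta=(x,y,z)$ in $Q$,
\[
[U]_\alpha=\sup_\Delta\frac{h_U(\Delta)}{\diam(\Delta)^\alpha},\qquad
\ar U_\alpha=\sup_\Delta\frac{h_U(\Delta)}{\area(\Delta)^{\alpha/2}}.
\]
\end{definition}

No continuity or measurability of $U$ is assumed. The function $h_U$ is symmetric and gauge invariant, and it vanishes on collinear triples. Clearly $[U]_\alpha\le\ar U_\alpha$.

\begin{example}
A continuous $\g$-valued $1$-form $A$ defines a transport by $U_A(x,y)=Y_1$, where $\dot Y_t=Y_tA(x+t(y-x))(y-x)$ and $Y_0=1$. Since $G$ is unitary, Duhamel's formula gives
\begin{equation}\label{eq:duhamel}
|U_A(x,y)-U_B(x,y)|\le|x-y|\sup_{[x,y]}|A-B|.
\end{equation}
If $A=s^{-1}ds$, then $U_A(x,y)=s(x)^{-1}s(y)$. The curvature $F_A=dA+A\wedge A$ is a distribution on the interior of $Q$. If it is a bounded function, $\|F_A\|_\infty$ denotes the essential supremum of $\max|F_A(e,e')|$, the maximum being over orthonormal pairs. Otherwise we put $\|F_A\|_\infty=\infty$.
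\end{example}

Below the continuous range, a connection is described by its line integrals. For $d=2$ the next space is that of \cite[Section~3]{CCHS}, with an equivalent norm.

\begin{definition}
Let $\frac23<\alpha<1$. A map $A\colon Q\times Q\to\g$ is \textbf{additive} if $A(x,y)+A(y,z)=A(x,z)$ for collinear $x,y,z$. The space $\Omega_\alpha$ consists of the additive maps with
\[
\|A\|_\alpha=\sup_{x\ne y}\frac{|A(x,y)|}{|x-y|^\alpha}
+\sup_{\Delta=(x,y,z)}\frac{|A(x,y)+A(y,z)+A(z,x)|}{\area(\Delta)^{\alpha/2}}<\infty .
\]
For $A\in\Omega_\alpha$ we put $U_A(x,y)=Y_1$, where $Y$ solves the Young equation $dY=Y\,dX$, $Y_0=1$, driven by $X_t=A(x,x+t(y-x))$.
\end{definition}

We can now state the main result.

\begin{theorem}[Non-abelian Wolfe theorem]\label{thm:main}
Let $U$ be a transport.
\begin{enumerate}
\item[(i)] One has $\Lambda:=[U]_2<\infty$ if and only if $U$ is gauge equivalent to $U_A$ for a continuous $1$-form $A$ with bounded curvature. In that case $\|F_A\|_\infty=\ar U_2$, and $A$ can be chosen with
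\[
|A(x)|+\frac{|A(x)-A(y)|}{|x-y|\,(1+|\log|x-y||)}\le C(\Lambda+\Lambda^2).
\]
\item[(ii)] Let $1<\alpha<2$. One has $\Lambda:=[U]_\alpha<\infty$ if and only if $U$ is gauge equivalent to $U_A$ for a $1$-form $A\in C^{\alpha-1}(Q)$. It can be chosen with $\|A\|_{C^{\alpha-1}}\le C(\Lambda+\Lambda^{\alpha/(\alpha-1)})$.
\item[(iii)] Let $\frac23<\alpha<1$. One has $\Lambda:=\ar U_\alpha<\infty$ if and only if $U$ is gauge equivalent to $U_A$ for some $A\in\Omega_\alpha$. It can be chosen with $\|A\|_\alpha\le C(\Lambda+\Lambda^4)$.
\item[(iv)] Let $0<\alpha<1$. If $\Lambda:=\ar U_\alpha<\infty$, then there is a function $g\colon Q\to G$ with
\[
|U^g(x,y)-1|\le C(\Lambda+\Lambda^2)\,|x-y|^\alpha\qquad(x,y\in Q).
\]
\end{enumerate}
\end{theorem}

\begin{remark}
The connection is unique up to gauge transformations of the natural regularity. Indeed, $U_{A'}=U_A^k$ means $U_{A'}(x,y)k(y)=k(x)U_A(x,y)$. In case (iii) this makes $k$ $\alpha$-H\"older. In cases (i) and (ii) it makes $k$ differentiable, with $dk=kA-A'k$. The theorem therefore identifies the spaces of gauge orbits on the two sides.
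\end{remark}

Part (iv) is proved in Section~\ref{sec:gauge}, parts (i) and (ii) in Section~\ref{sec:cont}, and part (iii) in Section~\ref{sec:young}. We first record two elementary estimates.

\begin{lemma}\label{lem:sub}
Let $U$ be a transport and $h=h_U$. For all $x,y,z,w\in Q$,
\begin{equation}\label{eq:sub}
h(x,y,z)\le h(w,x,y)+h(w,y,z)+h(w,z,x).
\end{equation}
Moreover, $h(0,x,y)\le C\ar U_\alpha|x-y|^{\alpha/2}$ for $\alpha>0$, and $h(0,x,y)\le C[U]_\alpha|x-y|^{\alpha-1}$ for $\alpha>1$.
\end{lemma}

\begin{proof}
In the gauge $g(x)=U(w,x)$ we have $|U^g(x,y)-1|=h(w,x,y)$, which gives \eqref{eq:sub}. The second claim holds because $(0,x,y)$ has area at most $\frac12\sqrt d\,|x-y|$.

For the last claim let $m=\lceil1/|x-y|\rceil$, $x_j=jx/m$ and $y_j=jy/m$. Apply \eqref{eq:sub} twice, first with $w=x_j$ and then with $w=y_j$. This gives
\[
h(0,x_{j+1},y_{j+1})\le h(0,x_j,y_j)+h(x_j,x_{j+1},y_{j+1})+h(x_j,y_j,y_{j+1}).
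\]
The last two triangles have diameter at most $(1+\sqrt d)|x-y|$. Now sum over $j<m$.
\end{proof}

\section{Gauge fixing at all scales}
\label{sec:gauge}

In this section we fix $0<\beta\le\alpha\le2$, and a transport $U$ such that
\begin{equation}\label{eq:hyp}
h_U(\Delta)\le\Lambda\diam(\Delta)^\alpha,\qquad h_U(0,x,y)\le\Lambda|x-y|^\beta
\end{equation}
for all triangles $\Delta$ and all $x,y\in Q$. The second bound serves only to start the construction.

If $g$ is the gauge that we are looking for, then $x\mapsto U(z,x)g(x)^{-1}$ should be regular near $z$. We construct smooth approximations $S_n(z,\cdot)$ of this function at scale $r_n=2^{-n}$, and we read off $g$ in the limit.

\subsection{Averaging}

For a smooth matrix-valued function $f$ we use the scaled norm of its $2$-jet,
\[
\|f\|_{n,x}=|f(x)|+r_n|\nabla f(x)|+r_n^2|\nabla^2f(x)|.
\]
Note that $\|f\|_{n+1,x}\le\|f\|_{n,x}\le4\|f\|_{n+1,x}$.

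Let $\pi$ be the nearest point projection onto $G$ for the Hilbert--Schmidt norm. For some $\eta>0$ it is defined and smooth near the closed $\eta$-neighbourhood of $G$. It satisfies $\pi(aX)=a\pi(X)$ for $a\in G$. Suppose that $f(x)$ and $f'(x)$ are within $\eta$ of the same element of $G$, and that $\|f\|_{n,x},\|f'\|_{n,x}\le3$. Then the chain rule gives
\begin{equation}\label{eq:pi}
\|\pi\circ f-\pi\circ f'\|_{n,x}\le C_\pi\|f-f'\|_{n,x},
\end{equation}
with $C_\pi$ independent of $n$.

For each $n$, let $(\varphi^n_q)$ be a smooth partition of unity on $Q$, indexed by $q\in r_n\mathbb Z^d\cap Q$, with $\varphi^n_q$ supported in $\{|x-q|_\infty<r_n\}$. We choose these by rescaling a fixed one. There is then a constant $C_1=C_1(d)$ such that
\begin{equation}\label{eq:pou}
\Big\|\sum_q\varphi^n_qf_q\Big\|_{n,x}\le C_1\max_{|q-x|_\infty<r_n}\|f_q\|_{n,x}.
\end{equation}

\subsection{The recursion}

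Put $K=(1+2C_\pi C_1)(8\sqrt d)^\alpha$. Choose $\varepsilon_0>0$ so small that
\begin{equation}\label{eq:eps}
(1+C_1)K\varepsilon_0\le\min\{\eta,1\},\qquad C_\pi C_1K\varepsilon_0\le\tfrac12 .
\end{equation}
Let $n_0$ be the least $n\ge0$ with $\Lambda r_n^\beta\le\varepsilon_0$, and set
\[
L=\Lambda r_{n_0}^{\beta-\alpha},\qquad\delta_n=Lr_n^\alpha\quad(n\ge n_0).
\]
Then $\Lambda r_n^\alpha\le\delta_n\le\varepsilon_0$. If $n_0=0$ we have $L=\Lambda$. If $n_0\ge1$ we have $\delta_{n_0}=\Lambda r_{n_0}^\beta>2^{-\beta}\varepsilon_0$, which bounds $r_{n_0}$ from below. In both cases
\begin{equation}\label{eq:L}
L\le C(\Lambda+\Lambda^{\alpha/\beta}).
\end{equation}

Let $\D_n=\{(z,x)\in Q\times Q:|z-x|_\infty<4r_n\}$. We define $S_n\colon\D_n\to G$ by $S_{n_0}(z,x)=U(z,0)$ and
\begin{equation}\label{eq:rec}
S_{n+1}(z,x)=\pi\Big(\sum_q\varphi^{n+1}_q(x)\,U(z,q)\,S_n(q,x)\Big).
\end{equation}
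Derivatives and jet norms of $S_n$ always refer to the second variable.

\begin{proposition}\label{prop:frames}
For all $n\ge n_0$, the map $S_n$ is well defined and smooth in its second variable. It satisfies
\begin{align}
\|S_n(z,\cdot)\|_{n,x}&\le2&&\text{for }(z,x)\in\D_n,\label{eq:F0}\\
\|S_n(z,\cdot)-U(z,z')S_n(z',\cdot)\|_{n,x}&\le K\delta_n&&\text{for }(z,x),(z',x)\in\D_n,\label{eq:F1}\\
\|S_{n+1}(z,\cdot)-S_n(z,\cdot)\|_{n,x}&\le C\delta_n&&\text{for }(z,x)\in\D_{n+1}.\label{eq:F2}
\end{align}
\end{proposition}

\begin{proof}
At $n=n_0$ all derivatives vanish, so \eqref{eq:F0} holds. The left side of \eqref{eq:F1} equals $h_U(z,z',0)$, which is at most $(8\sqrt d)^\beta\delta_{n_0}$ by \eqref{eq:hyp}.

Assume \eqref{eq:F0} and \eqref{eq:F1} for some $n$. Let $X(z,x)$ be the sum in \eqref{eq:rec}, for $(z,x)\in\D_{n+1}$. Since the $\varphi^{n+1}_q$ sum to one,
\[
X(z,\cdot)-S_n(z,\cdot)=\sum_q\varphi^{n+1}_q\,\big(U(z,q)S_n(q,\cdot)-S_n(z,\cdot)\big).
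\]
By \eqref{eq:pou} and \eqref{eq:F1}, this has $\|\cdot\|_{n+1,x}$-norm at most $C_1K\delta_n$. By \eqref{eq:eps}, $X(z,x)$ lies within $\eta$ of $S_n(z,x)$, and $\|X(z,\cdot)\|_{n+1,x}\le3$. Hence $S_{n+1}$ is defined and smooth. As $\pi\circ S_n=S_n$, the estimate \eqref{eq:pi} gives
\begin{equation}\label{eq:step}
\|S_{n+1}(z,\cdot)-S_n(z,\cdot)\|_{n+1,x}\le C_\pi C_1K\delta_n\le\tfrac12 .
\end{equation}
This proves \eqref{eq:F2}.

By \eqref{eq:F0}, the two derivative terms of $\|S_n(z,\cdot)\|_{n,x}$ add up to at most $1$. At scale $r_{n+1}$ they therefore add up to at most $\frac12$. Together with \eqref{eq:step} and $|S_{n+1}|=1$, this gives \eqref{eq:F0} for $n+1$.

It remains to prove \eqref{eq:F1} for $n+1$. The point is that the error of the previous step does not enter. For $(z,x),(z',x)\in\D_{n+1}$ we have
\[
X(z,\cdot)-U(z,z')X(z',\cdot)=\sum_q\varphi^{n+1}_q\,\big(U(z,q)-U(z,z')U(z',q)\big)\,S_n(q,\cdot).
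\]
The middle factor is constant in $x$ and has norm $h_U(z,z',q)\le\Lambda(8\sqrt d\,r_{n+1})^\alpha$. By \eqref{eq:pou} and \eqref{eq:F0}, the sum has $\|\cdot\|_{n+1,x}$-norm at most $2C_1(8\sqrt d)^\alpha\delta_{n+1}$. Both $X(z,x)$ and $U(z,z')X(z',x)$ are within $(1+C_1)K\delta_n\le\eta$ of $S_n(z,x)$. We may thus apply \eqref{eq:pi}. Since $\pi$ commutes with left multiplication by $U(z,z')$, we obtain \eqref{eq:F1} for $n+1$ by the choice of $K$.
\end{proof}

\begin{corollary}\label{cor:gauge}
The limit $g(x)^{-1}=\lim_nS_n(x,x)$ exists for all $x\in Q$. For $n\ge n_0$ and $(x,y)\in\D_n$,
\begin{equation}\label{eq:gauge}
|U^g(x,y)-S_n(x,x)^{-1}S_n(x,y)|\le C\delta_n .
\end{equation}
\end{corollary}

\begin{proof}
By \eqref{eq:F2} the limit exists, and $|g(x)^{-1}-S_n(x,x)|\le C\delta_n$. So $U^g(x,y)$ is within $C\delta_n$ of $S_n(x,x)^{-1}U(x,y)S_n(y,y)$. By \eqref{eq:F1}, $U(x,y)S_n(y,y)$ is within $K\delta_n$ of $S_n(x,y)$.
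\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(iv)]
By Lemma~\ref{lem:sub}, the hypothesis \eqref{eq:hyp} holds with $\beta=\alpha/2$ and a constant multiple of $\ar U_\alpha$. Since $\nabla S_{n_0}=0$ and $\alpha<1$, summing \eqref{eq:F2} gives
\[
|\nabla S_n(z,x)|\le C\sum_{m=n_0}^{n-1}Lr_m^{\alpha-1}\le CLr_n^{\alpha-1}\qquad\text{on }\D_n .
\]
If $0<|x-y|_\infty<4r_{n_0}$, choose $n\ge n_0$ with $2r_n\le|x-y|_\infty<4r_n$. Then \eqref{eq:gauge} yields $|U^g(x,y)-1|\le CL|x-y|^\alpha$.

If $|x-y|_\infty\ge4r_{n_0}$, then $n_0\ge1$ and $L|x-y|^\alpha\ge\delta_{n_0}>2^{-\beta}\varepsilon_0$. The same bound then follows from $|U^g-1|\le2$. We conclude by \eqref{eq:L}.
\end{proof}

\begin{remark}
The group enters the constants only through $\eta$ and $C_\pi$. For $G=U(N)$ one has $\pi(X)=X(X^*X)^{-1/2}$, whose derivatives near $G$ are bounded in operator norm independently of $N$. For these groups the constants in Theorem~\ref{thm:main} are therefore independent of $N$.
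\end{remark}

\section{Continuous connections}
\label{sec:cont}

For $\alpha>1$ the logarithmic derivatives of the frames $S_n$ converge. We show that their limit is the required connection, and then we identify its curvature.

\begin{proposition}\label{prop:cont}
Assume \eqref{eq:hyp} with $1<\alpha\le2$, and let $g$ be as in Corollary~\ref{cor:gauge}. Then $U^g=U_A$ for a $1$-form $A$ with $|A|\le CL$ and
\[
|A(x)-A(y)|\le CL\cdot\begin{cases}|x-y|^{\alpha-1}&\text{if }\alpha<2,\\ |x-y|\,(1+|\log|x-y||)&\text{if }\alpha=2.\end{cases}
\]
\end{proposition}

\begin{proof}
Let $a_n(z,x)=S_n(z,x)^{-1}\nabla S_n(z,x)$. For fixed $z$ this is a $\g$-valued $1$-form in $x$, and $a_{n_0}=0$. Recall that $S_n^{-1}=S_n^*$. From \eqref{eq:F0} and \eqref{eq:F2} we get
\begin{equation}\label{eq:an}
|a_{n+1}-a_n|+r_n|\nabla(a_{n+1}-a_n)|\le CLr_n^{\alpha-1}\qquad\text{on }\D_{n+1}.
\end{equation}
The logarithmic derivative is unchanged by a constant left factor. So \eqref{eq:F1} gives $|a_n(z,x)-a_n(x,x)|\le CLr_n^{\alpha-1}$ on $\D_n$. As $\alpha>1$, the limit $A(x)=\lim_na_n(x,x)$ exists, and
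\begin{equation}\label{eq:Aan}
|A(x)-a_n(z,x)|\le CLr_n^{\alpha-1}\qquad\text{for }(z,x)\in\D_n .
\end{equation}

Taking $n=n_0$ gives $|A|\le CLr_{n_0}^{\alpha-1}$. This implies the stated modulus of continuity when $|x-y|_\infty\ge4r_{n_0}$. Otherwise, choose $n\ge n_0$ with $2r_n\le|x-y|_\infty<4r_n$. Use \eqref{eq:Aan} with $z=x$ at both points, and bound $\nabla a_n$ by summing \eqref{eq:an}. We obtain
\[
|A(x)-A(y)|\le CLr_n^{\alpha-1}+CLr_n\sum_{m=n_0}^{n-1}r_m^{\alpha-2},
\]
which is the stated bound in both cases.

For the same $x,y,n$, the transport of the form $a_n(x,\cdot)$ from $x$ to $y$ is $S_n(x,x)^{-1}S_n(x,y)$. Hence \eqref{eq:duhamel}, \eqref{eq:Aan} and \eqref{eq:gauge} give
\[
|U^g(x,y)-U_A(x,y)|\le CL|x-y|^\alpha .
\]
Cut an arbitrary segment into $m$ equal pieces. Both transports are multiplicative, so on this segment they differ by $O(m^{1-\alpha})$. Thus they coincide.
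\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(ii)]
If $[U]_\alpha<\infty$, then \eqref{eq:hyp} holds with $\beta=\alpha-1$ by Lemma~\ref{lem:sub}. Apply Proposition~\ref{prop:cont} and \eqref{eq:L}.

Conversely, let $A\in C^{\alpha-1}$, and let $\Delta$ be a triangle of diameter $r$ with a vertex at $x$. Its holonomy is $1+\int_{\partial\Delta}A+O(r^2)$, and $\int_{\partial\Delta}A=\int_{\partial\Delta}(A-A(x))=O(r^\alpha)$.
\end{proof}

\begin{lemma}\label{lem:curv}
For every continuous $\g$-valued $1$-form $A$ on $Q$,
\[
\ar{U_A}_2=\|F_A\|_\infty\le4[U_A]_2\qquad\text{in }[0,\infty].
\]
\end{lemma}

\begin{proof}
For an oriented triangle put $\Phi(\Delta)=\int_{\partial\Delta}A+\int_\Delta A\wedge A$. This is additive under subdivision. Expand the holonomy to second order and use the uniform continuity of $A$. The holonomy of a triangle of diameter $r$ is then $1+\Phi(\Delta)+o(r^2)$, uniformly in $\Delta$.

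Cut $\Delta$ into $m^2$ similar triangles and let $m\to\infty$. We obtain
\[
|\Phi(\Delta)|\le\min\{\ar{U_A}_2\area(\Delta),\,[U_A]_2\diam(\Delta)^2\}.
\]
Let $\rho$ be a non-negative mollifier. By Stokes' theorem, $\int_\Delta F_A*\rho$ is an average of the values of $\Phi$ on translates of $\Delta$. Shrink a right isosceles triangle, for which $\diam^2=4\area$, to a point. This shows
\[
|(F_A*\rho)(e,e')|\le\min\{\ar{U_A}_2,\,4[U_A]_2\}
\]
for orthonormal $e,e'$. The same bound follows for $\|F_A\|_\infty$.

Conversely, suppose that $F_A$ is bounded, and let $A_\varepsilon$ be the mollifications of $A$. Their curvature is
\[
F_A*\rho_\varepsilon+A_\varepsilon\wedge A_\varepsilon-(A\wedge A)*\rho_\varepsilon .
\]
On compact subsets of the interior, its norm is at most $\|F_A\|_\infty+o(1)$. For a smooth unitary connection, the non-abelian Stokes formula bounds the distance from $1$ of the holonomy of $\Delta$ by the integral of the norm of the curvature over $\Delta$. Letting $\varepsilon\to0$ and using \eqref{eq:duhamel}, we get $h_{U_A}(\Delta)\le\|F_A\|_\infty\area(\Delta)$ for interior triangles. By continuity this holds for all triangles.
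\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(i)]
If $[U]_2<\infty$, then \eqref{eq:hyp} holds with $\alpha=2$ and $\beta=1$. Proposition~\ref{prop:cont} and \eqref{eq:L} provide $A$ with the stated estimate. All remaining claims follow from Lemma~\ref{lem:curv} and gauge invariance, since $[U]_2\le\ar U_2$.
\end{proof}

\section{Young case}
\label{sec:young}

Let now $\frac23<\alpha<1$. Once the gauge is fixed, line integrals are obtained from the transport by sewing. We recall the sewing lemma \cite[Lemma~4.2]{FH}. Let $\Xi_{s,t}$ be continuous in $0\le s\le t\le1$, and suppose that
\[
|\Xi_{s,t}-\Xi_{s,u}-\Xi_{u,t}|\le M|t-s|^\theta\qquad(s\le u\le t)
\]
for some $\theta>1$. Then the Riemann sums of $\Xi$ converge, and their limit is within $C_\theta M$ of $\Xi_{0,1}$.

We also use the standard estimates for linear Young equations \cite{FV}. If $A$ is additive and $|A(x,y)|\le L|x-y|^\alpha$, then $U_A$ is a transport, and
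\begin{equation}\label{eq:young}
|U_A(x,y)-1|\le CL|x-y|^\alpha,\qquad|U_A(x,y)-1-A(x,y)|\le CL^2|x-y|^{2\alpha}.
\end{equation}

\begin{lemma}\label{lem:log}
Let $U$ be a transport with $|U(x,y)-1|\le L|x-y|^\alpha$. Then $U=U_A$ for an additive map $A$ with $|A(x,y)|\le CL(1+L)|x-y|^\alpha$. The value $A(x,y)$ is the limit of $\sum_i(U(x_i,x_{i+1})-1)$ over partitions of $[x,y]$.
\end{lemma}

\begin{proof}
For consecutive subsegments with transports $U_1$ and $U_2$,
\begin{equation}\label{eq:defect}
(U_1U_2-1)-(U_1-1)-(U_2-1)=(U_1-1)(U_2-1).
\end{equation}
The sewing lemma with $\theta=2\alpha$ shows that the limit exists, and that $|A-(U-1)|\le CL^2|x-y|^{2\alpha}$. Replacing $U-1$ by $\log U$ does not change the limit. Hence $A$ is $\g$-valued and changes sign under reversal, and it is additive. By \eqref{eq:young}, the transports $U$ and $U_A$ differ by $O(|x-y|^{2\alpha})$. They coincide, by subdivision.
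\end{proof}

The next lemma is where the condition $\alpha>\frac23$ is needed.

\begin{lemma}\label{lem:thin}
In the situation of Lemma~\ref{lem:log},
\[
\|A\|_\alpha\le C(1+L)(L+\ar U_\alpha).
\]
Conversely, $\ar{U_A}_\alpha<\infty$ for every $A\in\Omega_\alpha$.
\end{lemma}

\begin{proof}
Call two affinely parametrized segments $\gamma,\gamma'\colon[0,1]\to Q$ an \emph{$(a,b)$-pair} if their lengths are at most $a$ and $\sup_t|\gamma_t-\gamma'_t|\le b$. Their restrictions to $[s,t]$ then form an $(a|t-s|,b)$-pair. We write $U(\gamma)=U(\gamma_0,\gamma_1)$, and similarly for $A$.

\emph{Step 1: the transports of a pair.} Let $M=2(L+\ar U_\alpha)$. We claim that every $(a,b)$-pair satisfies
\begin{equation}\label{eq:pairU}
|U(\gamma)-U(\gamma')|\le M(ab)^{\alpha/2}.
\end{equation}
If $a\le b$, both transports are within $La^\alpha$ of $1$. If $b\le a$, the triangles $(\gamma_0,\gamma_1,\gamma'_1)$ and $(\gamma_0,\gamma'_0,\gamma'_1)$ have area at most $ab$. The two connecting segments have transports within $Lb^\alpha$ of $1$. Comparing both sides with $U(\gamma_0,\gamma'_1)$ proves the claim.

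\emph{Step 2: the line integrals of a pair.} Put $\Xi_{s,t}=U(\gamma_s,\gamma_t)-U(\gamma'_s,\gamma'_t)$. By \eqref{eq:defect} and \eqref{eq:pairU},
\[
|\Xi_{s,t}-\Xi_{s,u}-\Xi_{u,t}|\le2LM\,(a|t-s|)^{3\alpha/2}\,b^{\alpha/2}.
\]
The Riemann sums of $\Xi$ converge to $A(\gamma)-A(\gamma')$. Since $3\alpha/2>1$, and since we may assume $a\le\sqrt d$, the sewing lemma gives
\begin{equation}\label{eq:pairA}
|A(\gamma)-A(\gamma')|\le C(1+L)M(ab)^{\alpha/2}.
\end{equation}

\emph{Step 3: triangles.} The altitude onto the longest side cuts any triangle into two right triangles. It therefore suffices to treat a right triangle, with legs $a\ge b$. Its long leg and its hypotenuse, issued from their common vertex, form a $(\sqrt2a,b)$-pair. The short leg contributes at most $CL(1+L)b^\alpha$, and $b^\alpha\le(ab)^{\alpha/2}$. So \eqref{eq:pairA} gives the bound on $\|A\|_\alpha$.

\emph{Step 4: the converse.} Let $A\in\Omega_\alpha$. The argument of Step 1 gives $|A(\gamma)-A(\gamma')|\le2\|A\|_\alpha(ab)^{\alpha/2}$ for all $(a,b)$-pairs. Put
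\[
X_t=A(\gamma_0,\gamma_t),\qquad Y_t=U_A(\gamma_0,\gamma_t),
\]
and define $X',Y'$ in the same way from $\gamma'$. Then $X-X'$ is $\frac\alpha2$-H\"older with constant $2\|A\|_\alpha(ab)^{\alpha/2}$. By \eqref{eq:young}, $Y$ and $Y'$ are $\alpha$-H\"older with constant $C\|A\|_\alpha$. The product rule for Young integrals gives
\[
Y_1(Y'_1)^{-1}-1=\int_0^1Y_t\,d(X-X')_t\,(Y'_t)^{-1}.
\]
As $\alpha+\frac\alpha2>1$, Young's inequality bounds this by $C\|A\|_\alpha(1+\|A\|_\alpha)(ab)^{\alpha/2}$. We conclude as in Step 3, using \eqref{eq:sub} to combine the two right triangles.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(iii)]
If $\Lambda=\ar U_\alpha<\infty$, part (iv) provides a gauge in which Lemma~\ref{lem:log} applies with $L=C(\Lambda+\Lambda^2)$. Lemma~\ref{lem:thin} gives $\|A\|_\alpha\le C(\Lambda+\Lambda^4)$. The converse is also contained in Lemma~\ref{lem:thin}.
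\end{proof}

\begin{remark}\label{rem:dist}
We spell out the relation between $\Omega_\alpha$ and distributions. Let $A\in\Omega_\alpha$. By Step 4 above, $A$ is continuous on $Q\times Q$.

Fix $v\ne0$ and an interior point $x_0$. For $x$ near $x_0$, let $\bar x$ be the projection of $x$ along $v$ to a transversal hyperplane through $x_0$, and put $\Psi(x)=A(\bar x,x)$. Then $A(x,x+tv)=\Psi(x+tv)-\Psi(x)$. Hence the limit
\[
A_v=\lim_{t\to0}t^{-1}A(\cdot,\cdot+tv)=\partial_v\Psi
\]
exists as a distribution on the interior of $Q$. Since $|\Psi(x)|\le C\|A\|_\alpha|x-x_0|^\alpha$ for the orthogonal hyperplane, $A_v$ belongs to $C^{\alpha-1}$. It is continuous and homogeneous in $v$, and the family $(A_v)$ determines $A$.

We call $A$ \textbf{linear} if $v\mapsto A_v$ is linear. In that case $A$ is the family of line integrals of a $1$-form of class $C^{\alpha-1}$. For $\alpha<1$ this is not automatic: consider $A(x,y)=a(y-x)$, where $a$ is odd, homogeneous of degree one, smooth away from $0$, and not linear.
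\end{remark}

\section{The Yang--Mills field on a closed surface}
\label{sec:YM}

Let $M$ be a closed surface, orientable or not, with a smooth positive area density. Let $G$ be connected. L\'evy \cite{Le1,Le2} constructed the Yang--Mills field as a family of $G$-valued random variables $H(\gamma)$, indexed by the rectifiable paths in $M$. With our order of multiplication, it has the following properties.
\begin{enumerate}
\item[(Y1)] Almost surely, $H(\gamma\gamma')=H(\gamma)H(\gamma')$ and $H(\gamma^{-1})=H(\gamma)^{-1}$, for any given composable paths.
\item[(Y2)] If $\gamma_n\to\gamma$ uniformly and in length, with fixed endpoints, then $H(\gamma_n)\to H(\gamma)$ in probability.
\item[(Y3)] Let $\gamma$ be a simple polygon in a fixed coordinate square, enclosing an area $s$. Then the law of $H(\gamma)$ has a density bounded by a constant times the heat kernel of $G$ at time $s$. In particular, $\|H(\gamma)-1\|_{L^q}\le C_q\sqrt s$ for all $q<\infty$.
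\end{enumerate}
In this section, constants may also depend on $M$, on the charts and on $q$.

\begin{theorem}\label{thm:YM}
Let $\frac23<\alpha<1$. Let $\phi_j\colon[0,1]^2\to M$ be finitely many smooth embeddings, such that the images of the open square cover $M$. There exist random $A_j\in\Omega_\alpha$, and $G$-valued random variables $g_j(p)$ for $p$ in the image of $\phi_j$, with the following properties.
\begin{enumerate}
\item[(a)] For all $x,y\in[0,1]^2$, almost surely
\[
U_{A_j}(x,y)=g_j(\phi_j(x))\,H(\phi_j[x,y])\,g_j(\phi_j(y))^{-1}.
\]
\item[(b)] The norm $\|A_j\|_\alpha$ has moments of all orders. Almost surely $A_j$ is linear, and hence is a $1$-form of class $C^{\alpha-1}$.
\item[(c)] On the overlaps of the open charts, the transition functions $g_jg_k^{-1}$ have locally $\alpha$-H\"older modifications.
\end{enumerate}
\end{theorem}

Thus the field is the holonomy of a connection of class $C^{\alpha-1}$ on a random principal bundle of class $C^\alpha$. Here $\alpha$ may be arbitrarily close to $1$.

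\begin{proof}
We work in one chart and omit $\phi_j$ from the notation. Put
\[
U(x,y)=H([0,x])\,H([x,y])\,H([y,0]).
\]

\emph{Step 1: a continuous version.} We have $|U(x,y)-U(x,y')|\le h_U(x,y,y')+|U(y,y')-1|$. Both terms are distances from $1$ of holonomies of triangles with area at most $|y-y'|$. By (Y3), the increments of $U$ in either variable are of order $|y-y'|^{1/2}$ in every $L^q$. Kolmogorov's criterion gives a continuous modification. It is almost surely a transport, by (Y1) and the density of rational collinear triples.

\emph{Step 2: the triangle bound.} Let $B\subset Q$ be a square of side $a$. For $x,y,z,z'\in B$, the inequality \eqref{eq:sub} and (Y3) give
\[
\|h_U(x,y,z)-h_U(x,y,z')\|_{L^q}\le\|h_U(x,z,z')+h_U(y,z,z')\|_{L^q}\le C(a|z-z'|)^{1/2}.
\]
Rescale $B^3$ to unit size and apply Kolmogorov's criterion. For large $q$, the random variable
\[
K_B=\sup_{\Delta\ne\Delta'\in B^3}\frac{|h_U(\Delta)-h_U(\Delta')|}{(a|\Delta-\Delta'|)^{\alpha/2}}
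\]
then satisfies $\|K_B\|_{L^q}\le Ca^{1-\alpha}$.

Consider the $O(4^n)$ squares of side $2r_n$ in $Q$ with corners in $r_n\mathbb Z^2$, for $n\ge1$. If $q(1-\alpha)>2$, the sum of $\mathbb E K_B^q$ over all these squares is finite. Every triangle lies in one of them, of side comparable to its diameter. Move the vertex opposite to the longest side to the foot of its altitude; then $h_U$ becomes $0$. This shows $\ar U_\alpha\le C\sup_BK_B$, so $\ar U_\alpha$ has moments of all orders.

Theorem~\ref{thm:main}(iii) now gives $g$ and $A$ with $U^g=U_A$. They are measurable functions of $U$, being defined by \eqref{eq:rec} and by limits of Riemann sums. With $g_j(x)=g(x)H([0,x])$ we obtain (a) and the moment bound in (b).

\emph{Step 3: linearity.} Fix linearly independent rational vectors $v,w$, and let $D=A_v+A_w-A_{v+w}$. For $m\ge1$ and small $r$, let $Z(x)$ be the loop which starts at $x$, makes $m$ times the two steps $rv$ and $rw$, and returns straight to $x$. Write $A(Z)$ for the sum of $A$ over its sides and $U_A(Z)$ for its holonomy.

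For fixed $m$ and $r\to0$, we have $(mr)^{-1}A(Z(\cdot))\to D$ as distributions. By \eqref{eq:young}, $U_A(Z)-1=A(Z)+O(r^{2\alpha})$ uniformly in $x$, and $2\alpha>1$. So, for every test function $\psi$ and along any sequence $r\to0$,
\[
|\langle D,\psi\rangle|\le\liminf_{r\to0}\frac1{mr}\int|\psi(x)|\,|U_A(Z(x))-1|\,dx .
\]
Bend the last side of $Z(x)$ slightly away from the other sides. This exhibits $Z(x)$ as a limit, uniformly and in length, of simple polygons of area at most $Cmr^2$. By (Y2) and (Y3), $\mathbb E|U_A(Z(x))-1|\le C\sqrt m\,r$, where $C$ depends on $v$ and $w$ but not on $m$. Fatou's lemma gives
\[
\mathbb E|\langle D,\psi\rangle|\le Cm^{-1/2}\|\psi\|_{L^1}.
\]
Since $m$ is arbitrary, $D=0$ almost surely. By continuity and homogeneity in the direction, $A$ is linear.

\emph{Step 4: transition functions.} Let $p,p'$ be close points in a compact part of the overlap of the charts $j$ and $k$. Let $\gamma$ be the path from $p$ to $p'$ which is a segment, of length $a$, in chart $j$. In chart $k$ it is a smooth curve. Let $\gamma_n$ be its inscribed polygon with $2^n$ sides, with vertices at dyadic parameters.

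The polygons $\gamma_n$ and $\gamma_{n+1}$ differ by $2^n$ triangles, each of area at most $C(a2^{-n})^3$. Let $\Lambda_k$ be the constant $\ar U_\alpha$ of chart $k$. Since $3\alpha/2>1$, we have almost surely
\[
|H(\gamma_n)-H(\gamma_0)|\le C\Lambda_k\sum_{i\ge0}2^i(a2^{-i})^{3\alpha/2}\le C\Lambda_ka^{3\alpha/2}.
\]
By (Y2) the same bound holds with $\gamma$ in place of $\gamma_n$. Combining this with (a) and \eqref{eq:young}, both $g_j(p)H(\gamma)g_j(p')^{-1}$ and $g_k(p)H(\gamma)g_k(p')^{-1}$ are within $Ra^\alpha$ of $1$. Here $R$ is a finite random variable that does not depend on $p,p'$. Hence, almost surely,
\[
|g_j(p)g_k(p)^{-1}-g_j(p')g_k(p')^{-1}|\le2Ra^\alpha .
\]
Extending from a countable dense set of points gives (c).
\end{proof}

\appendix
\section{Symbolic index}

\begin{center}
\begin{tabular}{lll}
\hline
Symbol & Meaning & Section\\
\hline
$U$, $U^g$ & transport and its gauge transform & \ref{sec:prelim}\\
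$U_A$, $F_A$ & transport and curvature of a connection & \ref{sec:prelim}\\
$h_U$ & distance from $1$ of the holonomy of a triangle & \ref{sec:prelim}\\
$[U]_\alpha$, $\ar U_\alpha$ & holonomy bounds by diameter and by area & \ref{sec:prelim}\\
$\Omega_\alpha$ & rough connections, given by line integrals & \ref{sec:prelim}\\
$\pi$ & nearest point projection onto $G$ & \ref{sec:gauge}\\
$r_n$, $\delta_n$ & scale $2^{-n}$ and the error at that scale & \ref{sec:gauge}\\
$S_n$, $\D_n$ & smooth frames and their domain & \ref{sec:gauge}\\
$H$ & Yang--Mills holonomy field & \ref{sec:YM}\\
\hline
\end{tabular}
\end{center}

\end{document}
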